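\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf A GRAUERT CRITERION FOR K\"AHLER CLASSES AND SUBSOLUTIONS}
\centerline{\bf ON COMPACT COMPLEX MANIFOLDS}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $\omega$ and $\chi_0$ be K\"ahler forms on a compact complex manifold $X$ of dimension $n\ge2$. The $J$-flow of Donaldson \cite{Do} and X.~X.~Chen \cite{C} looks for a metric $\chi\in[\chi_0]$ with $\omega\wedge\chi^{n-1}=c\chi^n$. Weinkove \cite{W} proved that on a surface the flow converges when $2c\chi_0-\omega>0$. In any dimension, by Song and Weinkove \cite{SW}, it converges exactly when some $\chi=\chi_0+\ddc\phi$ satisfies
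\begin{equation}\label{cone}
\chi>0,\qquad nc\,\chi^{n-1}-(n-1)\,\chi^{n-2}\wedge\omega>0 .
\end{equation}
Such subsolution conditions also give the a priori estimates on Hermitian manifolds \cite{Sz}. The remaining question is when a subsolution exists. Its simplest case, which is (\ref{cone}) for $n=2$, asks when a $(1,1)$ form $\theta$ satisfies $\theta+\ddc\phi>0$ for some $\phi$.

For closed forms on a K\"ahler manifold, the obstructions lie on analytic subvarieties. This is the theorem of Demailly and P\u aun \cite{DP} for K\"ahler classes. For (\ref{cone}) it was conjectured by Lejmi and Sz\'ekelyhidi \cite{LS} and proved in the work of G.~Chen \cite{GC}, Datar and Pingali \cite{DaP} and Song \cite{So}. These proofs use an ambient K\"ahler form to turn a volume inequality into strict positivity. The method of Chiose \cite{Ch} and Popovici \cite{Po} uses instead a bound on Monge-Amp\`ere masses (see \cite{GL}). Xia and Zhang \cite{XZ} have shown that this bound fails on the Hopf threefold.

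For line bundles no ambient hypothesis is needed. By Grauert's criterion \cite{Gr}, a line bundle on a compact complex manifold is ample if, on every irreducible subvariety of positive dimension, some power of it has two independent sections $s$ and $t$. We prove a transcendental version of this statement. The two sections are replaced by a function modelled on
$$\Phi(x,y)=\log|s(x)t(y)-t(x)s(y)|^2 ,$$
which, as a function of $y$, has a pole that moves with $x$. No K\"ahler form, closedness or mass bound is assumed.

We describe subsolution conditions by their support functions. Let $P=(P^{i\overline j})$ range over the nonnegative Hermitian $(1,1)$ vectors on $X$, and write $\la\xi,P\ra=\xi_{i\overline j}P^{i\overline j}$ for a real $(1,1)$ form $\xi$. A {\em constraint} is a continuous function $\sigma(P)$ which is concave and homogeneous of degree one on each fibre. A {\em strict subsolution} is a smooth function $\phi$ with
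$$\la\ddc\phi,P\ra>\sigma(P)\qquad\textrm{for all }P\neq0 .$$
A {\em weak subsolution} is an $L^1$ function which satisfies the non-strict inequality in the sense of distributions. Both $\theta+\ddc\phi>0$ and (\ref{cone}) are of this form (see section 2).

Let $\sigma$ be a constraint on a compact connected complex manifold $Y$. A {\em moving pole} for $\sigma$ is a function $\Phi\in L^1(Y\times Y)$ such that, for some Hermitian metric $\eta$ and some $\nu_0>0$,
\begin{enumerate}
\item[(a)] for almost every $y$, the function $\Phi(\cdot,y)$ is a weak subsolution;
\item[(b)] for almost every $x$, the function $\Phi(x,\cdot)$ is $\eta$-plurisubharmonic and has Lelong number at least $\nu_0$ at $x$.
\end{enumerate}
No strict inequality is required in (a), and $\Phi$ may have any further singularities.

By a {\em subvariety} we mean an irreducible analytic subset $V\subset X$ of positive dimension, possibly $X$ itself. For each one we fix a {\em smooth model} $\pi:Y\to V$, namely its strict transform in an embedded resolution by blow-ups with smooth centres. Constraints pull back by $\pi^*\sigma(P)=\sigma(\pi_*P)$.

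\begin{mainthm}
Let $\sigma$ be a constraint on a compact complex manifold $X$. Then $\sigma$ has a strict subsolution if and only if $\pi^*\sigma$ has a moving pole on the smooth model of every subvariety of $X$.
\end{mainthm}

In particular this characterizes (\ref{cone}) for arbitrary Hermitian forms $\omega$ and $\chi_0$. For the condition $\theta+\ddc\phi>0$, moving poles can be produced from a volume inequality. Given a smooth real $(1,1)$ form $\gamma$ on a compact complex manifold of dimension $N$, define, following Demailly \cite{De1},
$$v(\gamma)=\inf_{f\in C^\infty}\int_{\{\gamma+\ddc f>0\}}(\gamma+\ddc f)^N .$$
For a form $\theta$ on $X$, let $\theta_{Y\times Y}$ be the sum of the pull-backs of $\pi^*\theta$ from the two factors of $Y\times Y$.

\begin{theorem}\label{thmK}
Let $\theta$ be a smooth closed real $(1,1)$ form on a compact complex manifold $X$, with Bott-Chern class $\alpha$. The following are equivalent.
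\begin{enumerate}
\item[(i)] $X$ is K\"ahler and $\alpha$ is a K\"ahler class.
\item[(ii)] $v(\theta_{Y\times Y})>0$ for the smooth model $Y$ of every subvariety.
\item[(iii)] On the blow-up of $X\times X$ along the diagonal, with exceptional divisor $E$, the class $p_1^*\alpha+p_2^*\alpha-tE$ is nef for some $t>0$.
\end{enumerate}
If $\theta$ is not closed, (ii) still implies that $\theta+\ddc\phi>0$ for some smooth $\phi$.
\end{theorem}

Thus (ii) and (iii) are versions of the Nakai-Moishezon and Seshadri criteria in which the existence of a K\"ahler metric is part of the conclusion.

These results fall short of a criterion by intersection numbers. Demailly \cite{De1} conjectured that $v$ is always the volume of the class (see also \cite{KT}). That would allow $Y$ in place of $Y\times Y$ in (ii). It is known in Fujiki's class $\mathcal C$ \cite{To, LMMQ}, and we do not prove it in general. For the $J$-flow with K\"ahler data, the criteria of \cite{GC, So} are more explicit than ours.

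The new step is Theorem \ref{thmdec}. By duality, a failure of strict positivity gives a sequence of Gauduchon metrics along which bounded differences of subsolutions become constant. Then so does the normalized function $\Phi(x,\cdot)$. Since this function has a pole at $x$, the limit is confined to Lelong level sets, which are analytic by Siu's theorem \cite{Si}.

The other ingredients are adapted from earlier work. The duality is that of Lamari \cite{La}, and gradient bounds like (\ref{grad}) occur in Dinh and Sibony \cite{DS}. The use of the diagonal and the induction on subvarieties come from \cite{DP}. The gluing is that of B\l ocki and Ko\l odziej \cite{BK}, as developed by G.~Chen \cite{GC}. Ou \cite{Ou} has used Lelong numbers on a product, in a different way, to prove that leaves of foliations are algebraic.

Section 2 collects notation and three lemmas. Section 3 contains the decomposition theorem, and section 4 the gluing and the proof of the Main Theorem. Theorem \ref{thmK} is proved in section 5.

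\section{Preliminaries and notation}

Write $\ddc=\sqrt{-1}\partial\dbar$, and let $\nu(u,x)=\liminf_{z\to x}u(z)/\log|z-x|$ be the Lelong number. From now on $\omega$ is any Hermitian metric on $X$. On a compact connected complex manifold $Y$ of dimension $m\geq1$ we fix a Hermitian metric $\omega_Y$ and a smooth probability measure $dV$, and put $\tr P=\la\omega_Y,P\ra$.

The condition $\theta+\ddc\phi>0$ corresponds to $\sigma(P)=-\la\theta,P\ra$. For (\ref{cone}), the admissible $\chi$ at a point form an open convex set $\Gamma$, stable under adding nonnegative forms. Put $\sigma_0(P)=\inf_{\chi\in\Gamma}\la\chi,P\ra$. By separation, $\chi\in\Gamma$ if and only if $\la\chi,P\ra>\sigma_0(P)$ for all $P\ne0$. In an $\omega$-unitary frame, $\sigma_0$ is a fixed function of the eigenvalues of $P$. It is finite, concave and upper semicontinuous on the closed orthant, and hence continuous \cite[Theorem 10.2]{Ro}. So (\ref{cone}) corresponds to the constraint $\sigma_0(P)-\la\chi_0,P\ra$.

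A nonnegative $(m-1,m-1)$ form $T$ on $Y$ is a nonnegative $(1,1)$ vector times a volume form. Hence $\sigma(T)$ is a form of top degree, and $u$ is a weak subsolution when
$$\int_Y u\,\ddc T\ge\int_Y\sigma(T)\qquad\textrm{for all smooth }T\ge0 .$$
Since $\sigma\ge-C\tr$, such a $u$ is quasi-plurisubharmonic, and in particular lies in $W^{1,1}$. For each smooth $T\geq 0$, the measure $\ddc u\wedge T-\sigma(T)$ is nonnegative. Weak subsolutions are preserved by averaging and by adding constants. If $u_\delta$ is a mollification of $u$ in a chart, then the continuity of $\sigma$ gives
\begin{equation}\label{moll}
\la\ddc u_\delta,P\ra\ge\sigma(P)-o(1)\tr P
\end{equation}
as $\delta\to0$, uniformly on compact subsets of the chart.

\begin{lemma}\label{lemmax}
If $a$ and $b$ are weak subsolutions, then so is $\max(a,b)$. Moreover $w=\log(e^a+e^b)$ satisfies, for every smooth $T\ge0$,
\begin{equation}\label{lse}
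\ddc w\wedge T-\sigma(T)\ge\frac{e^{a-b}}{(1+e^{a-b})^2}\,\sqrt{-1}\,\partial(a-b)\wedge\dbar(a-b)\wedge T .
\end{equation}
\end{lemma}

\begin{proof}
Put $w_N=N^{-1}\log(e^{Na}+e^{Nb})$ and $s=e^{Na}/(e^{Na}+e^{Nb})$. For smooth $a$ and $b$,
$$\ddc w_N=s\,\ddc a+(1-s)\,\ddc b+Ns(1-s)\sqrt{-1}\,\partial(a-b)\wedge\dbar(a-b).$$
Apply this in a chart to $a_\delta$ and $b_\delta$, and use (\ref{moll}). The mollifications and their gradients converge in $L^1$ and almost everywhere. So each $w_N$ is a weak subsolution, and Fatou's lemma gives (\ref{lse}). Finally, $w_N\to\max(a,b)$ uniformly.
\end{proof}

The next lemma is Lamari's duality \cite{La} for a general constraint. By a {\em Gauduchon form} we mean a smooth strictly positive $(m-1,m-1)$ form $T$ with $\ddc T=0$. Such forms always exist \cite{Ga}.

\begin{lemma}\label{lemdual}
If a constraint $\sigma$ on $Y$ has no weak subsolution, then $\int_Y\sigma(T)>0$ for some Gauduchon form $T$.
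\end{lemma}

\begin{proof}
Suppose that $\int\sigma(T)\le0$ for all Gauduchon forms. Give the space $\mathcal E$ of smooth real $(m-1,m-1)$ forms the $C^0$ norm, and let $\mathcal N\subset\mathcal E$ be the kernel of $\ddc$. The open convex set
$$\Big\{(T,t)\in\mathcal E\times\mathbb R\ \Big|\ T>0,\ t<\int_Y\sigma(T)\Big\}$$
does not meet $\mathcal N\times\{0\}$. By the Hahn-Banach theorem, some continuous functional $L(T)-\lambda t$ with $L|_{\mathcal N}=0$ is positive on it. Evaluating at a Gauduchon form $T_0$ shows that $\lambda>0$, and we take $\lambda=1$. Then $L(T)\ge\int\sigma(T)$ for all $T\ge0$.

The adjoint of the elliptic operator $f\mapsto\ddc(fT_0)$ has only the constants in its kernel. So $\ddc$ maps $\mathcal E$ onto the top degree forms of integral zero. By the open mapping theorem in the $C^\infty$ topology, $L=\ddc u$ for a distribution $u$. As $\ddc u\ge-C\omega_Y$, this $u$ lies in $L^1$, and it is a weak subsolution.
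\end{proof}

We also need a standard potential (compare \cite[Lemma 2.1]{DP}). Let $Z$ be an analytic subset of a compact Hermitian manifold $(M,\Omega)$. Take a finite open cover, tuples $f_i$ of generators of the ideal sheaf of $Z$ on its members, and cutoff functions $\tau_i$ with $\sum\tau_i^2=1$. Put
$$h_Z=\sum_i\tau_i^2|f_i|^2 .$$

\begin{lemma}\label{lemlog}
There is a constant $A$ such that $\Theta_r=A\Omega+\ddc\log(h_Z+r)\ge0$ for all $0<r\le1$. If $Z$ is a proper submanifold, then the integrals $\int_M\Theta_r^j\wedge\Omega^{\dim M-j}$ are bounded independently of $r$.
\end{lemma}

\begin{proof}
Let $F_i=(f_i,\sqrt r)$ and $G_i=\tau_i\partial F_i+2F_i\partial\tau_i$. Then $\partial h_Z=\sum\la G_i,\tau_iF_i\ra$ and
$$\ddc h_Z=\sum_i\sqrt{-1}\,G_i\wedge\overline{G_i}+\sum_i\big(2\tau_i\ddc\tau_i-2\sqrt{-1}\,\partial\tau_i\wedge\dbar\tau_i\big)|F_i|^2 .$$
On the support of $\tau_i$ we have $|F_i|^2\le C(h_Z+r)$. The first claim follows from the Cauchy-Schwarz inequality.

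For the second, take coordinates $(z,w)$ in which $Z=\{w=0\}$. Near $Z$ we have $h_Z=H_{a\overline b}(z,w)w^a\overline{w}^b$ with $H$ smooth and positive definite. Hence $\log(h_Z+r)-\log(|w|^2+r)$ is the pull-back of a fixed smooth function by the holomorphic map $(z,w)\mapsto(z,w,[w:\sqrt r])$. It follows that locally
$$0\le\Theta_r\le C\,\ddc\big(|z|^2+|w|^2+\log(|w|^2+r)\big).$$
The powers of the right hand side have locally bounded mass, uniformly in $r$.
\end{proof}

In particular $\log h_Z$ is quasi-plurisubharmonic when $Z$ is nowhere dense.

Finally, let $\pi:Y\to V$ be a smooth model. For a composition of blow-ups with smooth centres, there is an effective exceptional divisor $D$ such that $\mathcal O(-D)$ is relatively positive. Restricting a small multiple of $\log|s_D|^2$ to $Y$ gives a quasi-plurisubharmonic function $\psi_Y$ and a constant $\ep_Y>0$ with
\begin{equation}\label{exc}
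\pi^*\omega+\ddc\psi_Y\ge\ep_Y\,\omega_Y .
\end{equation}

\section{Decomposition along analytic sets}

Let $S$ be the compact bundle over $Y$ of vectors $P\ge0$ with $\tr P=1$. Call a probability measure $\rho$ on $S$ {\em harmonic} if
$$\int_S\la\ddc f,P\ra\,d\rho=0\qquad\textrm{for all }f\in C^\infty(Y).$$
A Gauduchon form $T$ with $\int\omega_Y\wedge T=1$ can be written as $P_T\otimes(\omega_Y\wedge T)$ for a section $P_T$ of $S$. The push-forward $\rho_T$ of $\omega_Y\wedge T$ by $P_T$ is harmonic, and $\int_S\sigma\,d\rho_T=\int_Y\sigma(T)$.

\begin{theorem}\label{thmdec}
Suppose that a constraint $\sigma$ on $Y$ has a moving pole. Let $T_j$ be Gauduchon forms with
$$\int_Y\omega_Y\wedge T_j=1,\qquad\liminf_{j\to\infty}\int_Y\sigma(T_j)\ge0 .$$
Then a subsequence of $\rho_{T_j}$ converges weakly to an average $\int\rho_u\,d\lambda(u)$, where $\lambda$ is a probability measure, and each $\rho_u$ is a harmonic measure supported over a proper analytic subset of $Y$.
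\end{theorem}

\begin{proof}
Let $\Phi$, $\eta$ and $\nu_0$ be as in the definition of a moving pole. Put $\delta_j=-\int\sigma(T_j)$. For every weak subsolution $a$,
\begin{equation}\label{mass}
\ddc a\wedge T_j-\sigma(T_j)\ \textrm{ is a nonnegative measure of mass }\delta_j .
\end{equation}
The function $b_0(x)=\int\Phi(x,y)\,dV(y)$ is a weak subsolution. Hence $\delta_j\ge0$, and $\delta_j\to0$.

Let $\mathcal A$ be the set of {\em bounded} functions of the form $k=K(a-b)$, where $K>0$ is a constant and $a$, $b$ are weak subsolutions. The constant $K$ can always be increased, by replacing $a$ with a convex combination of $a$ and $b$. Thus $\mathcal A$ is a vector space containing the constants. It is a lattice by Lemma \ref{lemmax}, since $\max(k,0)=K(\max(a,b)-b)$.

We claim that for $k\in\mathcal A$ and $f\in C^\infty(Y)$,
\begin{equation}\label{claim}
\lim_{j\to\infty}\int_Yk\,\ddc f\wedge T_j=0 .
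\end{equation}
By (\ref{mass}), the measure $\ddc k\wedge T_j$ has total variation at most $2K\delta_j$. Since $a-b$ is bounded, integrating (\ref{lse}) gives
\begin{equation}\label{grad}
\int_Y\sqrt{-1}\,\partial k\wedge\dbar k\wedge T_j\le C_k\,\delta_j .
\end{equation}
Now $\int\ddc(kf)\wedge T_j=0$, and so
$$\int_Yk\,\ddc f\wedge T_j=-\int_Yf\,\ddc k\wedge T_j-2\,\mathrm{Re}\int_Y\sqrt{-1}\,\partial k\wedge\dbar f\wedge T_j .$$
The first term on the right is $O(\delta_j)$. The second is $O(\delta_j^{1/2})$, by (\ref{grad}) and the Cauchy-Schwarz inequality. This proves (\ref{claim}).

Next let $\mathcal P$ be the set of $\eta$-plurisubharmonic functions $u$ with $\int u\,dV=0$. It is a compact subset of $L^1(Y)$. For almost every $x$, the function
$$u_x=\Phi(x,\cdot)-b_0(x)$$
belongs to $\mathcal P$ and has $\nu(u_x,x)\ge\nu_0$. The map $x\mapsto u_x$ is measurable by Fubini's theorem.

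Let $g$ be smooth with $\int g\,dV=0$, and take $K>\sup|g|$. Then
$$\int_Yu_x\,g\,dV=K\Big(\int_Y\Phi(x,y)\Big(1+\frac{g(y)}K\Big)dV(y)-b_0(x)\Big).$$
The integral on the right is an average of weak subsolutions. The left hand side is bounded, because $\mathcal P$ is compact. So this function of $x$ lies in $\mathcal A$.

Consider the vector lattice in $C^0(\mathcal P)$ generated by the constants and the functionals $u\mapsto\int ug\,dV$. For each $F$ in it, $x\mapsto F(u_x)$ lies in $\mathcal A$. This lattice separates points, so it is dense in $C^0(\mathcal P)$ by the Stone-Weierstrass theorem.

Let $R_j$ be the push-forward of $\omega_Y\wedge T_j$ to $S\times\mathcal P$ by $x\mapsto(P_{T_j}(x),u_x)$. Pass to a subsequence converging weakly to a probability measure $R$. By (\ref{claim}) and density,
\begin{equation}\label{joint}
\int_{S\times\mathcal P}F(u)\,\la\ddc f,P\ra\,dR=0\qquad\textrm{for all }F\in C^0(\mathcal P),\ f\in C^\infty(Y).
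\end{equation}
Disintegrate $R$ over its marginal $\lambda$ on $\mathcal P$, with conditional measures $\rho_u$ on $S$. Applying (\ref{joint}) to a countable $C^2$-dense set of functions $f$ shows that $\rho_u$ is harmonic for $\lambda$-almost every $u$.

The Lelong number $\nu(u,x)$ is upper semicontinuous in $(u,x)\in\mathcal P\times Y$. So the condition $\nu(u,x)\ge\nu_0$, where $x$ is the base point of $P$, defines a closed subset of $S\times\mathcal P$. It carries every $R_j$, and therefore it carries $R$. Thus almost every $\rho_u$ is supported over $\{x\mid\nu(u,x)\ge\nu_0\}$. By Siu's theorem \cite{Si} this is a proper analytic subset of $Y$. Projecting to $S$ completes the proof.
\end{proof}

We can now pass from a moving pole to a strict inequality. Say that $\sigma$ is {\em solvable near} an analytic set $Z\subset X$ if it has a strict subsolution on a neighbourhood of $Z$ in $X$.

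\begin{proposition}\label{propstrict}
Let $\sigma$ be a constraint on $X$ which is solvable near every analytic subset of dimension less than $m$. Let $\pi:Y\to V$ be the smooth model of an $m$-dimensional subvariety, and suppose that $\pi^*\sigma$ has a moving pole. Then $\pi^*\sigma+\ep\tr$ has a weak subsolution on $Y$ for some $\ep>0$.
\end{proposition}

\begin{proof}
If not, Lemma \ref{lemdual} gives Gauduchon forms with $\int\omega_Y\wedge T_j=1$ and $\int\pi^*\sigma(T_j)>-1/j$. By (\ref{exc}) we have $\int\pi^*\omega\wedge T_j\ge\ep_Y$. So the limit $\rho=\int\rho_u\,d\lambda$ of Theorem \ref{thmdec} satisfies
\begin{equation}\label{two}
\int_S\pi^*\sigma\,d\rho\ge0,\qquad\int_S\la\pi^*\omega,P\ra\,d\rho>0 .
\end{equation}
Suppose that $\rho_u$ is supported over the proper analytic set $Z_u$. Then $\pi(Z_u)$ is analytic of dimension less than $m$. By hypothesis there are $\phi\in C^\infty(X)$ and $\ep_u>0$ such that
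$$\la\ddc\phi,Q\ra\ge\sigma(Q)+\ep_u\la\omega,Q\ra$$
for all $Q\ge0$ at points of $\pi(Z_u)$. Since $\rho_u$ is harmonic,
$$0=\int_S\la\ddc(\phi\circ\pi),P\ra\,d\rho_u\ge\int_S\pi^*\sigma\,d\rho_u+\ep_u\int_S\la\pi^*\omega,P\ra\,d\rho_u .$$
Thus $\int\pi^*\sigma\,d\rho_u\le0$, with strict inequality whenever $\int\la\pi^*\omega,P\ra\,d\rho_u>0$. This contradicts (\ref{two}).
\end{proof}

\section{Gluing and proof of the Main Theorem}

The following argument adapts \cite{BK} and \cite{GC} to a general constraint.

\begin{proposition}\label{propglue}
Let $\sigma$ be solvable near every analytic subset of $X$ of dimension less than $m$, and let $B\subset X$ be an analytic set of dimension $m$. Suppose that, on the smooth model of each $m$-dimensional component of $B$, the constraint $\pi^*\sigma+\ep\tr$ has a weak subsolution for some $\ep>0$. Then $\sigma$ is solvable near $B$.
\end{proposition}

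\begin{proof}
Let $\pi:Y\to B$ be the disjoint union of these models. Choose an analytic set $Z_0\subset B$ of dimension less than $m$ such that $B\setminus Z_0$ is smooth and $\pi$ is an isomorphism over it. Add a small multiple of $\log h_{Z_0}\circ\pi$ to the given weak subsolution, and decrease $\ep$. We obtain a weak subsolution $u\le-1$ of $\pi^*\sigma+3\ep\tr$ and a constant $b>0$ with
$$\nu(u,y)\ge b\qquad\textrm{for }y\in\pi^{-1}(Z_0).$$

Take finitely many coordinate balls $U_i''\Subset U_i\Subset U_i'$ such that the $U_i''$ cover $Y$. Take cutoff functions $0\le\tau_i\le1$, compactly supported in $U_i$ and equal to $1$ on $U_i''$. Fix $\kappa>0$ with $\kappa\,\ddc\tau_i\ge-\ep\omega_Y$ for all $i$. Let $u_i$ be the mollification of $u$ at scale $\delta$ in the $i$th chart, with a radial kernel supported in $\{\delta/2\le|z|\le\delta\}$. By (\ref{moll}), for small $\delta$ the function $u_i+\kappa\tau_i$ is a strict subsolution of $\pi^*\sigma$ on $U_i$.

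We need three estimates, valid for small $\delta$ with $C$ independent of $\delta$:
\begin{align}
|u_i-u_j|&\le C|u_i|/|\log\delta|&&\textrm{on }\overline U_i\cap\overline U_j,\label{e1}\\
u_i&\le b\log\delta+C&&\textrm{on }\overline U_i\cap\pi^{-1}(Z_0),\label{e2}\\
u_i&\ge2s\log\delta&&\textrm{on }\overline U_i\cap K .\label{e3}
\end{align}
In (\ref{e3}), $s>0$ is fixed and $K$ is any fixed compact set on which $\nu(u,\cdot)<s$.

To prove them, add a smooth function to $u$ to make it plurisubharmonic and at most $-1$ in the chart. Let $M(y,r)$ be its supremum on the ball of radius $r$ about $y$. This is continuous in $y$, and increasing and convex in $\log r$ for $r$ up to a fixed $r_0$. By convexity, for each fixed $L>1$,
$$M(y,L\delta)-M(y,\delta/L)\le C\,|M(y,\delta/L)|/|\log\delta| .$$
Harnack's inequality for the Poisson integral shows that the spherical mean at radius $r$ differs from $M(y,r)$ by at most $C(M(y,r)-M(y,r/2))$. A ball of radius $\delta$ in another chart lies between the balls of radii $\delta/L$ and $L\delta$, for a fixed $L$. These facts give (\ref{e1}). The slope $(M(y,r_0)-M(y,\delta))/\log(r_0/\delta)$ decreases to $\nu(u,y)$ as $\delta$ decreases to zero. This gives (\ref{e2}). By compactness the slope is less than $s$ throughout $K\cap\overline U_i$ for small $\delta$, which gives (\ref{e3}).

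Now fix $s>0$ with $4s<b$ and $4Cs<\kappa/2$. By Siu's theorem,
$$Z=Z_0\cup\pi(\{\nu(u,\cdot)\ge s\})$$
is analytic of dimension less than $m$. Choose a neighbourhood $W$ of $Z$ and a strict subsolution $\phi$ of $\sigma$ near $\overline W$. Put $K=Y\setminus\pi^{-1}(W)$. Consider the functions
$$u_i+\kappa\tau_i\ \textrm{ on }U_i,\qquad\quad\phi_\delta=\phi\circ\pi+3s\log\delta\ \textrm{ on }\pi^{-1}(W).$$
For small $\delta$, at each boundary point of the domain of one of these functions, another is larger by at least $\kappa/2$. There are three cases.
\begin{enumerate}
\item[(1)] The boundary of $\pi^{-1}(W)$ lies in $K$, where (\ref{e3}) applies.
\item[(2)] If $y\in\partial U_i$ and $u_i(y)\ge4s\log\delta$, choose $j$ with $y\in U_j''$. Then (\ref{e1}) gives $u_j(y)+\kappa\ge u_i(y)+\kappa/2$.
\item[(3)] If $y\in\partial U_i$ and $u_i(y)<4s\log\delta$, then $y\in\pi^{-1}(W)$ by (\ref{e3}), and $\phi_\delta(y)\ge u_i(y)+\kappa/2$.
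\end{enumerate}

So the regularized maximum $\psi$ of these functions, with parameter $\kappa/8$, is smooth on $Y$ (see \cite[Lemma I.5.18]{De2}). At each point $\ddc\psi$ dominates a convex combination of their complex Hessians. Hence $\psi$ is a strict subsolution of $\pi^*\sigma$ outside $\pi^{-1}(Z_0)$. By (\ref{e2}), $\psi=\phi_\delta$ near $\pi^{-1}(Z_0)$. A partition of unity then gives a smooth function $\tilde\psi$ on $X$ such that $\tilde\psi\circ\pi=\psi$, and $\tilde\psi=\phi+3s\log\delta$ near $Z_0$.

At points of $B$ we have $\ddc h_B\ge0$. At points of $B\setminus Z_0$, the equality $\la\ddc h_B,P\ra=0$ forces $P$ to be tangent to $B$. Therefore, on the compact set of vectors $P\geq0$ of unit trace over $B$, the continuous function $\la\ddc\tilde\psi,P\ra-\sigma(P)$ is positive wherever $\la\ddc h_B,P\ra$ vanishes. For large $N$, the function $\tilde\psi+Nh_B$ is a strict subsolution along $B$, and hence near $B$.
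\end{proof}

\begin{proof}[Proof of the Main Theorem]
Assume that moving poles exist. Every constraint is solvable near a finite set, by a large multiple of $|z|^2$. Propositions \ref{propstrict} and \ref{propglue} show by induction on the dimension that $\sigma$ is solvable near every analytic subset of $X$, including $X$ itself.

Conversely, let $\phi$ be a strict subsolution and let $\Delta\subset X\times X$ be the diagonal. By Lemma \ref{lemlog}, for small $t>0$,
$$\Phi(x,y)=\phi(\pi(x))+t\log h_\Delta(\pi(x),\pi(y))$$
is a moving pole on every smooth model, with $\nu_0=2t$.
\end{proof}

\section{The K\"ahler criteria}

In this section $\sigma(P)=-\la\theta,P\ra$, where $\theta$ need not be closed. A smooth real $(1,1)$ form $\gamma$ on a compact Hermitian manifold $(M,\Omega)$ is {\em nef} if for each $\ep>0$ there is a smooth $f$ with $\gamma+\ep\Omega+\ddc f>0$.

We use the theorem of Tosatti and Weinkove \cite{TW}. Given a Hermitian metric $g$ and a smooth positive volume form $\mu$ on a compact connected complex $N$-manifold, it provides a smooth function $f$ and a constant $b$ with $g+\ddc f>0$ and $(g+\ddc f)^N=e^b\mu$.

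\begin{proposition}\label{proppole}
Let $\gamma$ be a nef form on $Y\times Y$ with $v(\gamma)>0$, and let $\Delta$ be the diagonal. Then there are $t>0$ and a $\gamma$-plurisubharmonic function $\Phi$ with $\Phi\le t\log h_\Delta+C$.
\end{proposition}

\begin{proof}
Let $N=2m$, let $\Omega$ be a Hermitian metric on $Y\times Y$, and put $\ell_r=\log(h_\Delta+r)$. Take $A$ and $\Theta_r=A\Omega+\ddc\ell_r$ as in Lemma \ref{lemlog}, with $A$ so large that $\gamma+\Omega\le A\Omega$. For an open set $U$ and $0<t\le1$, that lemma gives
$$\int_U(A\Omega+t\Theta_r)^N\le\int_U(A\Omega)^N+Ct .$$
Fix a neighbourhood $U$ of $\Delta$ and $t>0$ for which the right hand side is less than $v(\gamma)$. Fix a smaller neighbourhood $U'\Subset U$ of $\Delta$. For each $0<r\leq1$ we can then choose a smooth positive volume form $\mu_r$ with
$$\mu_r>(A\Omega+t\Theta_r)^N\ \textrm{ on }U',\qquad\int_{Y\times Y}\mu_r\le v(\gamma).$$
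Since $\gamma$ is nef, \cite{TW} gives a solution of
$$(\gamma+r\Omega+\ddc\Phi_r)^N=e^{b_r}\mu_r,\qquad\gamma+r\Omega+\ddc\Phi_r>0,\qquad\sup\Phi_r=0 .$$
The left hand side dominates $(\gamma+\ddc\Phi_r)^N$ wherever $\gamma+\ddc\Phi_r>0$. So its integral is at least $v(\gamma)$, and $b_r\ge0$.

At a maximum point of $\Phi_r-t\ell_r$ we have
$$0<\gamma+r\Omega+\ddc\Phi_r\le A\Omega+t\Theta_r .$$
By the choice of $\mu_r$, this point lies outside $U'$. There $\ell_r$ is bounded below uniformly in $r$. Hence $\Phi_r\le t\ell_r+C$ everywhere, with $C$ independent of $r$. Any $L^1$ limit of $\Phi_r$ along a sequence $r\to0$ has the required properties.
\end{proof}

When $\gamma=\theta_{Y\times Y}$, a function $\Phi$ as in the proposition is a moving pole for $\pi^*\sigma$. Indeed, almost all of its slices are $\pi^*\theta$-plurisubharmonic. So we may take $\nu_0=2t$ and any Hermitian metric $\eta\ge\pi^*\theta$.

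\begin{proof}[Proof of Theorem \ref{thmK}]
Assume (ii), with $\theta$ not necessarily closed. Suppose inductively that $\sigma$ is solvable near all analytic sets of dimension less than $m$. Let $\pi:Y\to V$ be a smooth model of dimension $m$.

First, $\pi^*\sigma$ has a weak subsolution. Otherwise Lemma \ref{lemdual} gives a Gauduchon form with $\int\pi^*\theta\wedge T<0$. The range of $f\mapsto\ddc f\wedge T$ consists of all top degree forms of integral zero. So there is a smooth $f$ with $(\pi^*\theta+\ddc f)\wedge T<0$ everywhere. Then $\theta_{Y\times Y}+\ddc(f\circ p_1)$ is nowhere positive, which contradicts (ii).

Next, $\pi^*\theta$ is nef. To see this, add $\ep\psi_Y$ to the weak subsolution and use (\ref{exc}). Proposition \ref{propglue} then applies to the constraint of $\theta+\ep\omega$ with $B=V$. It gives $\theta+\ep\omega+\ddc\phi>0$ near $V$, and we pull this back to $Y$.

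Hence $\theta_{Y\times Y}$ is nef, and Proposition \ref{proppole} gives a moving pole on $Y$. By Propositions \ref{propstrict} and \ref{propglue}, $\sigma$ is solvable near all analytic sets of dimension $m$. The induction ends with $\theta+\ddc\phi>0$ on $X$. This proves the last assertion of the theorem, and that (ii) implies (i).

Now assume (iii). Let $q:\widehat X\to X\times X$ be the blow-up, and let $\beta$ be a smooth form in the class of $E$. Normalize a quasi-plurisubharmonic function $\ell$ by $\beta+\ddc\ell=[E]$, so that $\ell=\frac1{2\pi}\log h_\Delta\circ q+O(1)$. Given a smooth model $Y$, choose a modification $W\to Y\times Y$, with $W$ smooth, such that the map to $X\times X$ lifts to a holomorphic map $W\to\widehat X$.

The pull-back of $\theta_{Y\times Y}-t\beta$ to $W$ is nef. Normalizing the potentials to have supremum zero and taking a limit, we obtain a function $\psi\leq0$ which is plurisubharmonic with respect to this form. Then $\psi+t\ell$ is plurisubharmonic with respect to the pull-back of $\theta_{Y\times Y}$, and so it descends to $Y\times Y$. There it is at most $\frac t{2\pi}\log h_\Delta(\pi(x),\pi(y))+C$. It is therefore a moving pole, and the Main Theorem gives (i).

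Finally, assume (i). The class in (iii) is K\"ahler for small $t>0$, by the usual construction of metrics on a blow-up. By (\ref{exc}), the class of $\theta_{Y\times Y}$ contains a K\"ahler current, and so has positive volume. Demailly's inequality $v(\gamma)\ge\mathrm{Vol}([\gamma])$ holds for closed $\gamma$ on any compact complex manifold \cite[(3.2)]{De1}. This gives (ii), and completes the proof.
\end{proof}

\small
\begin{thebibliography}{LMMQ}
\bibitem[BK]{BK} B\l ocki, Z. and Ko\l odziej, S. {\em On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089-2093
\bibitem[C]{C} Chen, X. X. {\em On the lower bound of the Mabuchi energy and its application}, Int. Math. Res. Notices 12 (2000), 607-623
\bibitem[GC]{GC} Chen, G. {\em The $J$-equation and the supercritical deformed Hermitian-Yang-Mills equation}, Invent. Math. 225 (2021), 529-602
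\bibitem[Ch]{Ch} Chiose, I. {\em The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016), 603-615
\bibitem[DaP]{DaP} Datar, V. and Pingali, V. {\em A numerical criterion for generalised Monge-Amp\`ere equations on projective manifolds}, Geom. Funct. Anal. 31 (2021), 767-814
\bibitem[De1]{De1} Demailly, J.-P. {\em Holomorphic Morse inequalities and asymptotic cohomology groups: a tribute to Bernhard Riemann}, Milan J. Math. 78 (2010), 265-277
\bibitem[De2]{De2} Demailly, J.-P. {\em Complex analytic and differential geometry}, online book, 2012
\bibitem[DP]{DP} Demailly, J.-P. and P\u aun, M. {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004), 1247-1274
\bibitem[DS]{DS} Dinh, T.-C. and Sibony, N. {\em Decay of correlations and the central limit theorem for meromorphic maps}, Comm. Pure Appl. Math. 59 (2006), 754-768
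\bibitem[Do]{Do} Donaldson, S. K. {\em Moment maps and diffeomorphisms}, Asian J. Math. 3 (1999), 1-16
\bibitem[Ga]{Ga} Gauduchon, P. {\em Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977), 387-390
\bibitem[Gr]{Gr} Grauert, H. {\em \"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962), 331-368
\bibitem[GL]{GL} Guedj, V. and Lu, C. H. {\em Quasi-plurisubharmonic envelopes 2: bounds on Monge-Amp\`ere volumes}, Algebr. Geom. 9 (2022), 688-713
\bibitem[KT]{KT} Ko\l odziej, S. and Tosatti, V. {\em Morse-type integrals on non-K\"ahler manifolds}, Pure Appl. Math. Q. 17 (2021), 991-1004
\bibitem[La]{La} Lamari, A. {\em Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999), 263-285
\bibitem[LS]{LS} Lejmi, M. and Sz\'ekelyhidi, G. {\em The $J$-flow and stability}, Adv. Math. 274 (2015), 404-431
\bibitem[LMMQ]{LMMQ} Liu, B., Ma, X., Marinescu, G. and Qin, X. {\em Strong transcendental holomorphic Morse inequality on compact K\"ahler manifolds}, preprint, arXiv:2612.11167
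\bibitem[Ou]{Ou} Ou, W. {\em A characterization of uniruled compact K\"ahler manifolds}, preprint, arXiv:2501.18088
\bibitem[Po]{Po} Popovici, D. {\em Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016), 649-655
\bibitem[Ro]{Ro} Rockafellar, R. T. {\em Convex analysis}, Princeton University Press 1970
\bibitem[Si]{Si} Siu, Y.-T. {\em Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974), 53-156
\bibitem[So]{So} Song, J. {\em Nakai-Moishezon criterions for complex Hessian equations}, preprint, arXiv:2012.07956
\bibitem[SW]{SW} Song, J. and Weinkove, B. {\em On the convergence and singularities of the $J$-flow with applications to the Mabuchi energy}, Comm. Pure Appl. Math. 61 (2008), 210-229
\bibitem[Sz]{Sz} Sz\'ekelyhidi, G. {\em Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018), 337-378
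\bibitem[To]{To} Tosatti, V. {\em Transcendental Morse inequality on K\"ahler manifolds}, preprint, arXiv:2608.30153
\bibitem[TW]{TW} Tosatti, V. and Weinkove, B. {\em The complex Monge-Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010), 1187-1195
\bibitem[W]{W} Weinkove, B. {\em Convergence of the $J$-flow on K\"ahler surfaces}, Comm. Anal. Geom. 12 (2004), 949-965
\bibitem[XZ]{XZ} Xia, M. and Zhang, K. {\em A counterexample to the bounded mass property}, preprint, arXiv:2608.21053
\end{thebibliography}
\end{document}
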